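# Baxter Q-operators and the spectrum of open quantum spin chains of arbitrary Lie type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the open-chain analogue of the Frenkel–Hernandez theorem. We treat every untwisted quantum affine algebra and every tensor product of finite-dimensional simple modules. The boundaries are either quantum-group invariant, or diagonal with a free parameter at each end. We construct commuting Baxter operators as limits of double-row transfer matrices and prove that they are polynomials in $z+z^{-1}$ of the expected degree. Every eigenvalue of every double-row transfer matrix is then a $q$-character evaluated on such polynomials. For these boundaries this proves the analytic Bethe ansatz and its "doubling hypothesis".

## 1. Introduction

### 1.1. Previous results

For closed chains, Frenkel and Reshetikhin [FR] conjectured that every transfer-matrix eigenvalue is obtained from a $q$-character by substituting ratios of polynomials. Frenkel and Hernandez [FH] proved this in all untwisted types, using the asymptotic representations of [HJ]. The Bethe equations were established in [FJMM].

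For open chains [Sk], much less is known.

* **Rank one.** Oscillator Q-operators for diagonal boundaries were proposed by Frassek–Szécsényi [FS] and Baseilhac–Tsuboi [BT]. The paper [BT] leaves open their convergence, mutual commutativity and functional relations. TQ-relations were proved in [VW, Ts], and a factorization in [CVW]. Polynomiality and commutativity appear as a conjecture in [VW]. Rank-one spectra are also accessible by separation of variables [KMN].
* **Higher rank.** The nested Bethe ansatz produces eigenvectors for various chains of classical type [DG, LS], but it does not by itself account for all eigenvalues. The general predictions come from the analytic Bethe ansatz [MN, AMN, YB, ACDFR, NR], which assumes the form of the eigenvalues. Its *doubling hypothesis* says that they are closed-chain expressions with each Bethe root accompanied by its mirror image.
* **Universal constructions.** Appel and Vlaar constructed universal K-matrices and commuting boundary transfer matrices in all untwisted types [AV1, AV2, AV3]. They pose a boundary version of the $q$-character theory as an open problem.

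To my knowledge, no description of all eigenvalues in general type, and no construction of Q-operators in that generality, was known. The method of [FH] does not apply directly. Prefundamental modules are modules over a Borel subalgebra only, and the boundary algebras lie in neither Borel subalgebra.

### 1.2. The main theorem

Let $\mathfrak g$ be a simple Lie algebra with nodes $I$. Put $\hat I=I\cup\{0\}$, $(\alpha_i,\alpha_i)=2d_i$ and $q_i=q^{d_i}$. Let $U=U_q(L\mathfrak g)$, over $\mathbb F=\overline{\mathbb C(q)}$. There is an isomorphism $\mathbb F\cong\mathbb C$ sending $q$ to any given transcendental number. So all algebraic statements below hold for transcendental $q\in\mathbb C$ and arbitrary complex parameters.

We consider two kinds of boundary, defined precisely in §2.

* **Case 1:** $X=I$. This is the $U_q(\mathfrak g)$-invariant chain. It exists in every type.
* **Case 2:** $X=I\setminus\{j\}$, where $\alpha_j$ has coefficient $1$ in the highest root. The two ends carry parameters $\xi,\eta\in\mathbb F^\times$. For $\mathfrak{sl}_2$ this is the augmented $q$-Onsager setting of [BT].

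Let $\mathfrak l\subset\mathfrak g$ be the Levi subalgebra with simple roots $X$, and put $U_X=U_q(\mathfrak l)$. Let $W$ be a tensor product of finite-dimensional simple $U$-modules, with highest weight $\lambda$ and highest $\ell$-weight $(\Psi_i(s))_{i\in I}$.

Each simple module $V$ gives a double-row transfer matrix $T_V(z)\in\operatorname{End}(W)(z)$, normalized in §4. These matrices commute with each other and with $U_X$. Let $W[\mu]$ be the $U_X$-isotypic component of highest weight $\mu=\lambda-\sum n_i\alpha_i$. Let $\mathcal A\subset\operatorname{End}W[\mu]$ be the algebra generated by the Taylor coefficients of all $T_V(z)$.

Put
$$
b_i(s)=\frac{s^2-q_i^2}{q_i^2s^2-1}\left[\frac{(s-\xi)(s-\eta)}{(1-\xi s)(1-\eta s)}\right]^{\delta_{ij}},\qquad D_i(s)=b_i(s)\frac{\Psi_i(s)}{\Psi_i(1/s)},
$$
where the bracket is absent in Case 1. Note that $b_i(s)b_i(1/s)=D_i(s)D_i(1/s)=1$.

Write the $q$-character of $V=L(M)$ as $M\cdot F_V$, with $F_V$ a polynomial in the $A_{i,a}^{-1}$. For a commuting tuple $Q=(Q_i(z))_{i\in I}$ define
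$$
\mathfrak a_i(s)=D_i(s)\prod_{l\in I}\frac{Q_l(sq^{(\alpha_i,\alpha_l)})}{Q_l(sq^{-(\alpha_i,\alpha_l)})},\qquad
\mathcal T_V[Q](z)=M\Big|_{Y_{i,a}=\frac{Q_i(az/q_i)}{Q_i(azq_i)}}\cdot F_V\Big|_{A_{i,a}^{-1}=\mathfrak a_i(az)} .
$$

**Theorem 1.**

**(a) Q-operators.** *Assume Case 1, or Case 2 with $\xi\eta$ outside a countable set. There are unique monic polynomials $Q_i$ in $z+z^{-1}$, of degree $n_i$ and with coefficients in $\mathcal A$, such that*
$$T_V(z)=\mathcal T_V[Q](z)\quad\text{on }W[\mu],\text{ for every simple }V.\tag{1}$$
*In Case 1, and in Case 2 when $\xi\eta$ is $q$-adically small, $z^{n_i}Q_i(z)$ is the $q$-adic limit of $T_V(z)/T_V(0)$ along the Kirillov–Reshetikhin modules $V=L(Y_{i,q_i}Y_{i,q_i^3}\cdots Y_{i,q_i^{2k-1}})$.*

**(b) Spectrum.** *In both cases and for all $\xi,\eta$, every joint eigenvalue of the transfer matrices on $W[\mu]$ has the form $V\mapsto\mathcal T_V[Q]$. Here each $Q_i$ is a nonzero scalar polynomial in $z+z^{-1}$ of degree at most $n_i$.*

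**(c) Bethe equations.** *In (b), let $s$ be a simple zero of $Q_i$. Suppose that $sq^{\mathbb Z}$ contains no further zero of $\prod_l Q_l$, no zero or pole of any $D_l$, and no pole of $T_{L(Y_{i,1})}$. Then $\mathfrak a_i(s)=-1$.*

No genericity of $W$ and no diagonalizability is assumed. I do not treat other boundary conditions, in particular non-diagonal ones. Nor do I claim that every solution of the Bethe equations gives an eigenvalue.

### 1.3. Method

A transfer matrix is the image, under the universal R-matrix, of a zonal spherical function on $U$. We prove two facts about these functions.

1. Their restrictions to the loop Cartan subalgebra are doubled $q$-characters (Theorem 3).
2. For a dense set of boundary parameters, this restriction determines the transfer matrix (Theorem 4).

The second fact is an affine analogue of Letzter's restriction theorem [Le]. It lets us detect cancellations of boundary poles on highest weight vectors alone. This bounds the degree of Kirillov–Reshetikhin transfer matrices uniformly, so their limit is a polynomial. The idea of taking this limit comes from [HJ, YNZ, BT]. The symmetry $z\leftrightarrow1/z$ then follows from a parity argument for classical Miura opers.

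## 2. Notation and quoted results

The algebra $U$ has generators $e_i,f_i,k_i^{\pm1}$ for $i\in\hat I$, with
$$\Delta e_i=e_i\otimes1+k_i\otimes e_i,\qquad \Delta f_i=f_i\otimes k_i^{-1}+1\otimes f_i.$$
Its antipode is $S$ and its counit is $\varepsilon$. The subalgebras $U^+$ and $U^-$ are generated by the $e_i$ and the $f_i$ respectively. The algebra $U$ is graded by the affine root lattice, and $\deg$ denotes the coefficient of $\alpha_0$.

The Drinfeld generators are $x^\pm_{i,r}$ and $h_{i,r}$. We put $\mathcal H=\mathbb F[h_{i,r}:r>0]\subset U^+$. Modules are finite-dimensional of type 1, and $V(a)$ is the pullback of $V$ by $x\mapsto a^{\deg x}x$.

We use two non-archimedean absolute values on $\mathbb F$, both trivial on $\mathbb C$. The *$q$-adic* one has $|q|<1$. The *$\hbar$-adic* one comes from Puiseux expansion in $\hbar=\log q$, and has valuation ring $\mathcal O$. Bars and $\equiv$ refer to reduction modulo the maximal ideal of $\mathcal O$. The $\mathcal O$-algebra generated by the $e_i$ reduces to $U(\mathfrak n\oplus t\mathfrak g[t])$. Suitably scaled root vectors and $h_{i,r}$ reduce to their classical counterparts [Be].

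**(F1) $q$-characters** [FR, FM]. The variable $Y_{i,a}$ stands for the $\ell$-weight with $i$-th component $q_i\frac{1-as/q_i}{1-asq_i}$ and other components $1$.

* The map $\chi_q$ is an injective ring homomorphism on the Grothendieck ring. That ring is the polynomial ring on the classes of $V_{i,a}=L(Y_{i,a})$.
* Each monomial of $L(M)$ is $M$ times a product of factors $A^{-1}_{l,b}$. The number of factors is its *height*. The operators $x^\pm_{i,r}$ change $\ell$-weights by factors $A_{i,b}^{\pm1}$.
* For each $i$, all $q$-characters lie in $\mathbb Z[Y_{l,a}^{\pm1}\ (l\neq i),\ Y_{i,a}(1+A_{i,aq_i}^{-1})]$.
* Put $\varkappa=r^\vee h^\vee$. The lowest monomial of $L(M)$ is obtained from $M$ by $Y_{i,a}\mapsto Y^{-1}_{\bar i,aq^{\varkappa}}$. The highest monomials of its two duals are obtained by $Y_{i,a}\mapsto Y_{\bar i,aq^{\pm\varkappa}}$.
* In $V_{i,a}$ only factors $A^{-1}_{l,aq^n}$ with $n>0$ occur. Its monomials other than the highest and the lowest are nontrivial monomials in the $Y^{\pm1}_{l,aq^n}$ with $0<n<\varkappa$.

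Sums over the monomials of a module are taken with multiplicity. For a product of factors $A_{i,a}^{-1}$, the symbols $b(\cdot)$ and $D(\cdot)$ denote the substitutions $A_{i,a}^{-1}\mapsto b_i(az)$ and $A_{i,a}^{-1}\mapsto D_i(az)$.

**(F2) Kirillov–Reshetikhin modules** [H]. Let $Z_{i,k,a}=L(Y_{i,a}Y_{i,aq_i^2}\cdots Y_{i,aq_i^{2k-2}})$. Each of its monomials of positive height contains the factor $A^{-1}_{i,aq_i^{2k-1}}$.

**(F3) Coproduct and reflection** [Da, C]. We have $\Delta h_{i,r}=h_{i,r}\otimes1+1\otimes h_{i,r}$ modulo terms of $\mathfrak g$-weights $(-\beta,\beta)$ with $\beta>0$.

The involution $\sigma:x^\pm_{i,r}\mapsto -x^\mp_{i,-r}$ reverses the coproduct. Pullback by $\sigma$ acts on $\ell$-weights by $Y_{i,a}\mapsto Y_{i,1/a}^{-1}$, and hence by $A_{i,a}\mapsto A_{i,1/a}^{-1}$. We write $V^\sigma$ and $m^\sigma$.

**(F4) R-matrices** [Da, FR, FH]. The universal R-matrix $\mathcal R$ is a Cartan factor, acting by $q^{-(\nu,\nu')}$ on weights $(\nu,\nu')$, times a sum of terms in $U^+_\beta\otimes U^-_{-\beta}$. Both $\mathcal R$ and $\mathcal R'=\mathcal R_{21}^{-1}$ satisfy $R\Delta=\Delta^{\rm op}R$ and $(\Delta\otimes1)R=R_{13}R_{23}$.

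On simple modules with a generic relative shift, both are scalar multiples of the same rational matrix. We write $R_{V,W}$ for its normalization fixing the product of highest weight vectors. Then $R_{V,W}^{-1}=(R_{W,V})_{21}$.

Let $w_+\in W$ be the highest weight vector. The diagonal entry $\langle w_+|\mathcal R|w_+\rangle$ in the second leg is a series in $\mathcal H$ times a Cartan element. Its eigenvalue $\langle m,\Psi\rangle$ on an $\ell$-weight $m$ is multiplicative in $m$, and $\langle A_{i,s},\Psi\rangle=\Psi_i(1/s)$.

**(F5) Cyclicity** (a special case of the main theorem of [C]). There is a finite set $\Sigma$, depending only on $\mathfrak g$, with the following property. If $b/a\notin\Sigma$, then $V_{l,b}\otimes Z_{i,k,a}$ is generated by the product of highest weight vectors.

**(F6) K-matrices** [Ko, AV1, AV2]. Let $w_X$ be the longest element of the Weyl group $\mathsf W_X$ of $\mathfrak l$. Let $\tau$ be the involution of $\hat I$ induced by $-w_X$ modulo $\delta$. It fixes $0$ in Case 1 and exchanges $0$ and $j$ in Case 2. Define
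$$\psi(e_i)=-f_{\tau i},\qquad\psi(f_i)=-e_{\tau i},\qquad\psi(k_i)=k_{\tau i}^{-1}.$$

For $l\in\hat I\setminus X$ let $E_l$ be Lusztig's root vector $T_{w_X}(e_{\tau l})$, normalized as in [AV1]. Choose scalars $c_l$ with $\prod_l c_l=1$. The algebra $B_{\mathbf c}$ generated by $U_X$ and the elements $f_l+c_lE_lk_l^{-1}$ is a right coideal.

Its semi-standard universal K-matrix has the form $K_{\mathbf c}=K^0\sum_{n\ge0}\Upsilon_n$. Here $\Upsilon_0=1$, and $\Upsilon_n\in U^+_{n\delta}$ is polynomial in $\mathbf c$. The factor $K^0$ is the quantum Weyl group element of $w_X$ times an invertible operator that is scalar on weight spaces and monomial in roots of the $c_l$. The element $K=K_{\mathbf c}$ satisfies
$$Kb=\psi(b)K\quad(b\in B_{\mathbf c}),\qquad \Delta K=(1\otimes K)\,(\psi\otimes1)(\mathcal R')\,(K\otimes1).\tag{2}$$
On $V(z)$ it acts by a power series in $z$. For simple $V$, this series is a scalar series times a rational matrix.

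**(F7) Miura transformation** (Drinfeld–Sokolov, Feigin–Frenkel; see [F, §8.2]). Let $u$ take values in $\mathfrak h^*$, the Cartan subalgebra of the Langlands dual of $\mathfrak l$. Give $\partial^nu$ degree $n+1$.

Let $p_{-1}$ be the principal nilpotent element. The operator $\partial+p_{-1}-u$ is brought to canonical form by a unique unipotent gauge transformation. The components of height $h$ of this transformation are differential polynomials of degree $h$.

The coefficients $J_1,\dots,J_{|I|}$ of the canonical form are homogeneous. They freely generate the differential algebra
$$\mathcal W=\bigcap_{i\in X}\mathbb C\big[\partial^n(u_i^2-2\partial u_i),\ \partial^n(\omega_l,u)\ (l\ne i)\big]_{n\geq 0},\qquad u_i=\langle u,\alpha_i^\vee\rangle.$$
For $X=\emptyset$ this means all differential polynomials. The derivative-free parts $J_p^0$ freely generate $\mathbb C[\mathfrak h^*]^{\mathsf W_X}$.

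## 3. Spherical functions

Let $\varrho$ be the Hopf automorphism $e_i\mapsto q_i^{-1}e_i$, $f_i\mapsto q_if_i$. Then $\varrho^2=S^2$ and $\psi\varrho=\varrho^{-1}\psi$. For two parameter sets $\mathbf c,\mathbf c'$ put
$$B=B_{\mathbf c},\quad K=K_{\mathbf c},\qquad B'=\varrho^{-1}(B_{\mathbf c'}),\quad\tilde K=\varrho(K_{\mathbf c'})^{-1}.$$
Thus $\tilde K$ is the dual K-matrix. Applying $\varrho$ to (2) gives
$$\tilde K\psi(b)=S^2(b)\tilde K\quad(b\in B'),\qquad\Delta\tilde K=(\tilde K\otimes1)\,(\psi S^{-1}\otimes1)(\mathcal R')\,(1\otimes\tilde K).\tag{3}$$

Call a linear functional $\phi$ on $U$ *spherical* if $\phi(b'xb)=\varepsilon(b')\varepsilon(b)\phi(x)$ for all $b\in B$ and $b'\in B'$. Such a functional vanishes on elements of nonzero $\mathfrak g$-weight.

Given $V$, define $N$ by $N^*=V(z)$, and let $V^\natural$ be the pullback of $N$ by $\psi$. Then
$$\operatorname{Hom}(N,V^\natural)=V^\natural\otimes V(z),\qquad x\cdot G=\psi(x_{(1)})\,G\,S(x_{(2)}).$$
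By (2), (3) and the coideal property, the vector $v=K$ is $B$-invariant and the covector $v'=\operatorname{Tr}(\tilde K\,\cdot)$ is $B'$-invariant. So
$$\Phi_V^\circ(x)=v'(xv)=\operatorname{Tr}_N\big(\tilde K\psi(x_{(1)})KS(x_{(2)})\big)$$
is a spherical functional with values in $\mathbb F((z))$.

The next proposition is the spherical-function form of the fusion property in [AV3].

**Proposition 2.** *The map $V\mapsto\Phi^\circ_V$ is a ring homomorphism from the Grothendieck ring to functionals on $U$ under convolution.*

*Proof.* All operators under the trace preserve submodules of $N$, so the map is additive.

Write $\mathcal R'=r\otimes r'=\tilde r\otimes\tilde r'$. By (2) and (3), the trace over $N_1\otimes N_2$ is the $z$-adically convergent sum
$$\operatorname{Tr}_{N_1}\!\big(\tilde K\psi(S^{-1}(\tilde r)x_{(2)}r)KS(x_{(4)})\big)\ \operatorname{Tr}_{N_2}\!\big(\tilde r'\tilde K\psi(x_{(1)})Kr'S(x_{(3)})\big).$$
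The intertwining property of $\mathcal R'$ gives $x_{(2)}r\otimes r'S(x_{(3)})=rx_{(3)}\otimes S(x_{(2)})r'$. Now use cyclicity of the second trace and the identity $S^{-1}(\tilde r)r\otimes r'\tilde r'=1$. What remains is the convolution of the two functionals. ∎

For a monomial $m$, let $m(z)$ be its shift by $z$. Let $[m]$ be the character of $\mathcal H$ given by the doubled $\ell$-weight $m(z)\,m(z)^\sigma$.

**Theorem 3 (doubling).** *After fixing the origin of the spectral parameter, the following holds for every simple $V=L(M)$. We have $V^\natural\cong V(z)^\sigma$. There is a series $p_V\in\mathbb F[[z]]^\times$ such that $\Phi_V=\Phi^\circ_V/p_V$ is rational in $z$ and*
$$\Phi_V|_{\mathcal H}=\sum_{m\in\chi_q(V)}b(m/M)\,[m].\tag{4}$$
*In Case 2, the parameters $\xi$ and $1/\eta$ are fixed nonzero multiples of $c_0$ and $c_0'$, and $\xi\eta\,c_0'/c_0\equiv1$.*

*Proof.* **Step 1: rigidity of $q$-characters.** Multiply functionals on $\mathcal H$ by declaring the $h_{i,r}$ primitive. By (F3), restriction to $\mathcal H$ is multiplicative on spherical functionals.

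Decompose $V^\natural\otimes V(z)$ into $\ell$-weight spaces. This writes $\Phi_V^\circ|_{\mathcal H}$ as a sum of products $n\cdot m'(1/z)\cdot m(z)$. Here $m$ is a monomial of $V$, $m'(1/z)$ is an $\ell$-weight of $V^\natural$, and $n$ is a functional killing a power of the augmentation ideal. Since $z$ is an indeterminate, the character $m'(1/z)m(z)$ determines both $m$ and $m'$.

Let $C$ be the commutative ring spanned by the products $n\cdot m'(1/z)$. We obtain a ring homomorphism $\chi'$ from the Grothendieck ring to $C[Y^{\pm1}_{i,a}]$. Only monomials of $\chi_q(V)$ occur in $\chi'(V)$.

Let $y_{i,a}\in C$ be the coefficient of $Y_{i,a}$ in $\chi'(V_{i,a})$. By (F1), the monomial $1$ arises exactly once in $\chi_q(V_{\bar i,aq^{-\varkappa}})\chi_q(V_{i,a})$, namely as $Y_{i,a}^{-1}Y_{i,a}$. It therefore belongs to the trivial composition factor and to no other. So its coefficient in $\chi'$ of this product is $1$, and $y_{i,a}$ is a unit.

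We claim that $\chi'$ is $\chi_q$ followed by the substitution $Y_{i,a}\mapsto y_{i,a}Y_{i,a}$. After rescaling the variables we may assume $y_{i,a}=1$. Suppose $\chi'\ne\chi_q$. Let $d\geq1$ be the least height at which some $Y_{i,a}^{-1}(\chi'-\chi_q)(V_{i,a})$ is nonzero, and let $P_{i,a}$ be its part of height $d$.

The class of $L(M)$ is the product of the corresponding fundamental classes, plus a combination of such products with lower highest monomials. Hence the part of height $d$ in $M^{-1}(\chi'-\chi_q)(L(M))$ is the sum of the $P_{i,a}$ over the factors of $M$.

Apply this to $Z_{i,k,a}$ and $Z_{i,k-1,aq_i^2}$, and subtract. By (F2), $P_{i,a}$ is divisible by $A^{-1}_{i,aq_i^{2k-1}}$ for every $k$. So all $P_{i,a}$ vanish, a contradiction.

**Step 2: the mirror module.** The map $K$ identifies the weight spaces of $N$ and $V^\natural$. So $V_{i,a}^\natural$ is simple with lowest weight $-\omega_i$, and it is isomorphic to $V_{i,a}^\sigma(\zeta_i/z)$ for a constant $\zeta_i$. Since $v$ has weight zero,
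$$y_{i,a}=p_i(az)\,Y^{-1}_{i,\zeta_i/(az)}\qquad\text{for some }p_i\in\mathbb F((z))^\times .$$

By Step 1, the image of $Y_{i,a}A_{i,aq_i}^{-1}$ under $Y_{l,b}\mapsto Y^{-1}_{l,\zeta_l/(bz)}$ is an $\ell$-weight of $V^\natural_{i,a}$. There is only one $\ell$-weight of weight $\alpha_i-\omega_i$, and comparison with it gives $\zeta_l=\zeta_i$ for each neighbour $l$ of $i$. So all $\zeta_i$ are equal.

Rescaling the Drinfeld generators by $x\mapsto a^{\deg x}x$ multiplies their common value by $a^2$. We fix the origin so that $\zeta_i=1$. Then
$$\Phi_V^\circ|_{\mathcal H}=\sum_m p(m)[m],\qquad p(Y_{i,a})=p_i(az),$$
with $p$ multiplicative. For $V=L(M)$, the lowest $\ell$-weight of the simple module $V^\natural$ is thus $M(z)^\sigma$. Hence $V^\natural\cong V(z)^\sigma$.

Put $p_V=p(M)$. It equals $v'(Pv)$ for a projector $P$ that is rational in $z$ and independent of $\mathbf c,\mathbf c'$. So $\Phi_V$ is rational by (F6).

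**Step 3: the boundary parameters in Case 2.** Up to a Cartan factor, $x^+_{j,-1}$ lies in $U^-$, and it involves $f_0$ once and $f_j$ not at all. The element $E_0$ involves $e_j$ once and $e_0$ not at all. Hence
$$x^+_{j,-1}v=u^-f_0v=-c_0\,u^-E_0v=-c_0\,u^-u^+e_jv$$
for fixed elements $u^\pm\in U_X\cap U^\pm$.

The vector $e_jv$ is a $U_X$-lowest weight vector, so $u^-u^+$ acts on it by a scalar. Thus $x^+_{j,-1}v=\kappa c_0\,e_jv$. In the same way $v'x^+_{j,-1}=\kappa'c_0'\,v'e_j$.

At $q=1$ both computations apply to $x^+_{j,-1}$ the same $\mathfrak l$-module isomorphism, namely the one sending $f_0$ to $-E_0$. So $\kappa,\kappa'\ne0$ and $\kappa/\kappa'\equiv1$. The rescaling in Step 2 does not change this ratio. We define $\xi=\kappa c_0$ and $\eta=(\kappa'c_0')^{-1}$.

**Step 4: a rank-one computation.** It remains to show that $p(A^{-1}_{i,aq_i})=b_i(s)$, where $s=azq_i$. Take $V=V_{i,a}$, and put $m_1=Y_{i,az}Y^{-1}_{i,1/(az)}$. The $\ell$-weights of $V^\natural\otimes V(z)$ that differ from $m_1$ by factors $A_{i,b}^{\pm1}$ are
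$$m_1,\qquad m_-=m_1A_{i,s}^{-1},\qquad m_+=m_1A_{i,1/s},\qquad m_2=m_1A_{i,s}^{-1}A_{i,1/s}.$$
Each has multiplicity one. Together they span a direct summand for the operators $x^\pm_{i,r}$.

Write $x_r=x^+_{i,r}$. We have $[h_{i,1},x_r]=(q_i+q_i^{-1})x_{r+1}$. So $x_r$ acts as $s^rx_0$ along $m_-\to m_1$ and $m_2\to m_+$. It acts as $s^{-r}x_0$ along $m_-\to m_2$ and $m_1\to m_+$.

Let $g_1,g_2$ be the contributions of the paths through $m_1,m_2$ to the nonzero map $x_0^2:m_-\to m_+$. The relation $x_1x_0=q_i^2x_0x_1$ reads $s^{-1}g_1+sg_2=q_i^2(sg_1+s^{-1}g_2)$. Hence
$$g_1/g_2=(s^2-q_i^2)/(q_i^2s^2-1).$$

Let $v_1,v_2$ be the components of $v$ at $m_1,m_2$, and put $\pi_n=v'(v_n)$. We must compute $\pi_2/\pi_1$.

For $i\in X$, the equations $x_0v=0$ and $v'x_0=0$ each give a two-term relation. Multiplying these relations gives $\pi_1g_1=\pi_2g_2$.

For $i=j$, the equations $(x_{-1}-\xi x_0)v=0$ and $v'(x_{-1}-\eta^{-1}x_0)=0$ give in the same way
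$$(s-\xi)(s^{-1}-\eta^{-1})\,\pi_1g_1=(s^{-1}-\xi)(s-\eta^{-1})\,\pi_2g_2 .$$

In both cases $\pi_2/\pi_1=b_i(s)$. Finally, each $b_i$ is regular and nonzero at $0$, and the Cartan matrix is invertible. So each $p_i$ is regular and nonzero at $0$. ∎

Call the boundary *good* in Case 1, and in Case 2 if $\xi\eta\equiv-1$.

**Theorem 4 (restriction).** *For a good boundary, a spherical functional that vanishes on $\mathcal H$ vanishes on $U^+$.*

*Proof.* We may assume that $\phi$ is $\mathbb F$-valued. Suppose $\phi|_{U^+}\neq0$, and let $n$ be least with $\phi|_{U^+_{n\delta}}\ne0$.

Sphericity gives the following for $x\in U^+$, $i\in X$ and $l\in\hat I\setminus X$:
$$\phi(e_ix)=\phi(xe_i)=\phi([f_i,x])=0,\qquad \phi(xE_l)-\vartheta_l\,\phi(E_lx)=c_l^{-1}\phi([f_l,x]).\tag{5}$$
Here $\vartheta_l\in q^{\mathbb Z}c_l'/c_l$. So $\vartheta_l\equiv1$ in Case 1 and $\vartheta_l\equiv-1$ in Case 2. If $xE_l$ has weight $n\delta$, the right side of the last equation vanishes by minimality of $n$.

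Scale $\phi|_{U^+_{n\delta}}$ so that it is integral with nonzero reduction $\bar\phi$, and extend $\bar\phi$ by zero to other weights. Let $\mathfrak u$ be the nilradical of the affine parabolic subalgebra with Levi factor $\mathfrak l$. The first relations in (5) show that $\bar\phi$ is nonzero on $U(\mathfrak u)$ and is $\operatorname{ad}\mathfrak l$-invariant there.

Let $\varsigma$ be the identity of $\mathfrak u$ in Case 1, and the automorphism $(-1)^{\operatorname{ad}\omega_j^\vee}$ in Case 2. In both cases its fixed subalgebra is $t\mathfrak l[t]$. Consider the set of $y\in\mathfrak u$ such that
$$\bar\phi(xy)=\bar\phi(\varsigma(y)x)\quad\text{for all }x\in U(\mathfrak u).$$
This is an $\mathfrak l$-stable Lie subalgebra. It contains the $E_l$ by (5), so it is all of $\mathfrak u$.

Let $p$ be the least PBW degree on which $\bar\phi|_{U(\mathfrak u)}$ is nonzero. Then $P(y)=\bar\phi(y^p)$ is a nonzero polynomial on a finite-dimensional quotient of $\mathfrak u$.

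If $\varsigma y=-y$, then $\bar\phi(xy+yx)=0$, so the induced functional on $S^p\mathfrak u$ kills $yS^{p-1}\mathfrak u$. Thus $P$ factors through the projection onto $t\mathfrak l[t]$. There it is invariant under $\operatorname{ad}\mathfrak l[t]$. It vanishes on $t\mathfrak h[t]$, because $\phi|_{\mathcal H}=0$.

Modulo any power of $t$, an element of $t\mathfrak l[t]$ whose coefficient of $t$ is regular semisimple is conjugate into $t\mathfrak h[t]$. Such elements are dense, so $P=0$. This is a contradiction. ∎

## 4. Transfer matrices

We introduce a parameter $y$ by replacing $W$ with $W(1/y)$. From now on $\Psi$ and $D_i$ refer to this shifted module. The chain in Theorem 1 is the case $y=1$.

For simple $V=L(M)$ define the power series in $y$
$$T_V(z)=\langle M(z)M(z)^\sigma,\Psi\rangle^{-1}\,(\Phi_V\otimes\pi_W)(\mathcal R).\tag{6}$$
Up to a scalar, this is Sklyanin's double-row trace $\operatorname{Tr}_N\big(\tilde K\,(\psi\otimes1)(\mathcal R)\,K\,\mathcal R^{-1}\big)$, in the form used in [BT, Appendix G]. Equivalently,
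$$T_V(z)=p_V^{-1}\,v'\,\bar R_{V^\natural,W}\,R_{V(z),W}\,v.\tag{7}$$
Here $\bar R$ is the rational R-matrix normalized to have diagonal entry $1$ at (lowest weight vector)$\,\otimes\,w_+$.

**Proposition 5.**

1. *$T_V$ is rational in $z$ and $y$, commutes with $U_X$, and is a scalar at $y=0$. Moreover $T_{V(a)}(z)=T_V(az)$.*
2. *If $[L(M)][L(M')]=\sum[L(M'')]$, then*
$$T_{L(M)}T_{L(M')}=\sum D\big(M''/(MM')\big)\,T_{L(M'')}.\tag{8}$$
*All transfer matrices commute. The expressions $\mathcal T_V[Q]$ also satisfy (8).*
3. *$T_Vw_+=\mathcal T_V[1]\,w_+$.*
4. *$T_V$ is a power series in $z$ whose coefficients are Laurent polynomials in $y,\xi,\eta$. On $W[\mu]$, its constant term is the scalar $\mathcal T_V[(z^{-n_i})_i](0)$.*
5. *Let $M_-$ be the lowest monomial of $V$. For a good boundary, $T_V(z)=D(M_-/M)\,T_{V^\sigma}(1/z)$.*

*Proof.* (1) Rationality follows from (7), and the shift property is clear. Applying $\Phi_V\otimes1$ to $\mathcal R\Delta(x)=\Delta^{\rm op}(x)\mathcal R$ gives commutation with each $x\in U_X$. At $y=0$ only the finite-type part of $\mathcal R$ remains. There $\Phi_V$ kills every term except the Cartan factor, so $T_V=\Phi_V(1)$.

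(2) and (3) follow from Proposition 2, Theorem 3 and (F4), because $\langle A_{i,s}^{-1}A_{i,1/s},\Psi\rangle=\Psi_i(s)/\Psi_i(1/s)$.

(4) In (7), replace $\bar R$ by the proportional series $\mathcal R'$. Every factor is then a power series in $z$, and every normalizing scalar is an invertible power series. All coefficients depend regularly on the parameters. This gives the first assertion.

At $z=0$, a term of $\mathcal R$ of weight $\beta$ survives only if $\beta$ does not involve $\alpha_0$. A term of $\mathcal R'$ of weight $\beta'$ survives only if $\beta'$ does not involve $\alpha_{\tau0}$. The trace forces $\beta-\beta'\in\mathbb Z\delta$. Hence $\beta=\beta'$, and this weight is supported on $X$.

On a $U_X$-lowest weight vector of $W[\mu]$, only $\beta=0$ contributes. The eigenvalue is therefore $q^{2(\operatorname{wt}M,\lambda)}e_V(\mu)$, where $e_V$ is a finite exponential sum independent of $W$. The expression $\mathcal T_V[(z^{-n_i})](0)$ has the same form. By (3) the two exponential sums agree at all dominant weights, so they are equal.

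(5) By (4) and $b_i(s)b_i(1/s)=1$, the spherical functional $\Phi_V(z)-b(M_-/M)\,\Phi_{V^\sigma}(1/z)$ vanishes on $\mathcal H$. By Theorem 4 it vanishes on $U^+$. Now use (6). ∎

## 5. Formal Q-operators

Fix $\mu$, and consider tuples $Q_i\in z^{-n_i}(1+z\mathcal A[[z]])$. For all such tuples,
$$\mathfrak a_i(0)=q^{2(\alpha_i,\mu+\rho)}(\xi\eta)^{\delta_{ij}}.$$
Call the parameters *contracting* if all $\mathfrak a_i(0)$ have $q$-adic absolute value less than $1$. Since $\mu$ is $X$-dominant, this always holds in Case 1. In Case 2 it holds when $\xi\eta$ is small.

**Lemma 6.** *Suppose the parameters are contracting, and let $V=Z_{i,k,q_i}$. For every tuple $Q$ as above,*
$$\mathcal T_V[Q](z)\big/\mathcal T_V[Q](0)\ \longrightarrow\ z^{n_i}Q_i(z)\qquad(k\to\infty)$$
*coefficientwise in the $q$-adic topology.*

*Proof.* We have $\mathcal T_V[Q]=\frac{Q_i(z)}{Q_i(zq_i^{2k})}F_V(\mathfrak a)$. The constant term of $F_V(\mathfrak a)$ is a scalar of absolute value $1$. It suffices to show that each of its other coefficients tends to $0$.

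Consider a monomial of $V$ of height $d$. By (F1), all its factors $A^{-1}_{l,a}$ have $|a|\le1$. Suppose $d<k$. Then for some $p$ with $k-d\le p\le k$, the monomial does not contain $A^{-1}_{i,q_i^{2p}}$. The module $V$ is a subquotient of $Z_{i,p,q_i}\otimes Z_{i,k-p,q_i^{2p+1}}$. By (F2), all factors of our monomial come from the second tensor factor. So they satisfy $|a|\le|q|^{2(k-d)}$.

Let $\vartheta=\max_l|\mathfrak a_l(0)|<1$, and let $n\geq1$. By the ultrametric inequality, the monomial contributes at most
$$C_n\vartheta^d|q|^{2\max(k-d,0)}\le C_n\max(\vartheta,|q|^2)^k$$
to the coefficient of $z^n$. The constant $C_n$ is independent of $k$ and of the monomial. The same bound therefore holds for the sum. ∎

**Proposition 7.** *For contracting parameters, (1) has a unique solution with $Q_i\in z^{-n_i}(1+z\mathcal A[[z]])$. In Case 2 the same holds for all $\xi\eta$ outside a countable set. Each coefficient of $Q_i$ is a Laurent polynomial in $y,\xi,\eta$ divided by a polynomial in $\xi\eta$.*

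*Proof.* By (8) and the shift property, it suffices to solve (1) for $V=V_{i,1}$, $i\in I$. The constant terms agree by Proposition 5(4).

At order $z^n$, the new coefficients of the $Q_l$ enter linearly through a scalar matrix $\mathsf M_n$. This matrix is independent of $y$ and polynomial in $\xi\eta$. So it suffices to prove that $\mathsf M_n$ is invertible for contracting parameters.

Suppose $\mathsf M_ng=0$. Then the tuples $(z^{-n_i})$ and $(z^{-n_i}(1+g_iz^n))$ give the same $\mathcal T_V$ modulo $z^{n+1}$ for fundamental $V$. By (8) they do so for all $V$. Lemma 6 now gives $g=0$. ∎

## 6. Polynomiality

**Lemma 8.** *Let $W'$ be a tensor product of simple modules. There is a polynomial $d_{W'}$, independent of $k$ and with $d_{W'}(0)=1$, such that*
$$d_{W'}(aq_i^{2k})\,R_{Z_{i,k,a},W'}\qquad\text{and}\qquad d_{W'}(1/a)\,R_{W',Z_{i,k,a}}$$
*are Laurent polynomials in $a$.*

*Proof.* Every simple module is a subquotient of a tensor product of fundamental modules with the same highest weight. Normalized R-matrices are induced by the corresponding products of fundamental ones. So we may assume $W'=V_{l,b}$.

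The same remark applied to $Z_{i,k,a}$ bounds the order of a pole at any one point, independently of $k$. Indeed, only boundedly many of the $k$ fundamental factors can be singular there.

The leading polar coefficient gives a module map that kills the product of highest weight vectors. So there is no pole where that vector is cyclic. By (F5), the poles of the second matrix have $b/a\in\Sigma$.

Now apply $\sigma$, which reverses tensor products and reflects strings. The products of highest and of lowest weight vectors generate the same submodule. It follows that the poles of the first matrix have $b/(aq_i^{2k})$ in a fixed finite set. ∎

Call the boundary *special* in Case 1. In Case 2, call it special if $\xi=q_j^{n'}$ and $\eta=-q_j^{n''}$, with positive integers $n',n''$ large enough to make the parameters contracting. Special boundaries are good, and they are Zariski dense.

**Proposition 9.** *For a special boundary and any $y\in\mathbb F^\times$, the series $Q_i$ of Proposition 7 are Laurent polynomials.*

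*Proof.* Let $W^\partial=\bigotimes_l(V_{l,1}\otimes V_{l,-1})$. In Case 2, tensor it further with $Z_{j,n',q_j^{1-n'}}\otimes Z_{j,n'',-q_j^{1-n''}}$. Its highest $\ell$-weight $\Psi^\partial$ satisfies
$$b_l(s)=(-1)^{\delta_{lj}}\,\Psi^\partial_l(1/s)^{-1},$$
with no sign in Case 1.

Let $V=Z_{i,k,q_i}$ and $w=q_i^{2k}z$. By (F4), formula (4) can be rewritten as
$$\Phi_V(h)=\operatorname{Tr}_{V(z)}\big(G\,\langle w^\partial_+|R_{V(z),W^\partial}|w^\partial_+\rangle\,\iota(h)\big),\qquad h\in\mathcal H .$$
Here $G$ acts by signs on weight spaces, and $\iota$ is the algebra map $h_{l,r}\mapsto h_{l,r}-h_{l,-r}$.

By Lemma 8, the restriction of $d_{W^\partial}(q_iw)\Phi_V$ to $\mathcal H$ has no poles in $\mathbb F^\times$. Each polar coefficient of $d_{W^\partial}(q_iw)\Phi_V$ at a point of $\mathbb F^\times$ is thus a spherical functional vanishing on $\mathcal H$. Theorem 4 gives
$$d_{W^\partial}(q_iw)\,\Phi_V(x)\in\mathbb F[z^{\pm1}]\qquad\text{for all }x\in U^+.\tag{9}$$

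Next consider the two R-matrices in (7). The module $V^\natural\cong V(z)^\sigma$ is the dual of $Z=Z_{i,k,a}$, where $aw$ is a constant independent of $k$. Hence $\bar R_{V^\natural,W}$ is a partial transpose of $R_{Z,W}^{-1}=(R_{W,Z})_{21}$.

By Lemma 8 there are polynomials $d_1,d_2$, independent of $k$ and with constant term $1$, such that
$$d_1(wy)\,d_2(w/y)\,d_{W^\partial}(q_iw)\,T_V(z)$$
is a Laurent polynomial in $y$. By (6) and (9), its coefficients are Laurent polynomials in $z$.

Now fix $y$. We have found a polynomial $d$, independent of $k$ and with $d(0)=1$, such that $d(q_i^{2k}z)T_V(z)$ is a Laurent polynomial. By Proposition 5(4) and 5(5), $T_V$ is regular at $0$ and at $\infty$. So $d(q_i^{2k}z)T_V(z)/T_V(0)$ is a polynomial of degree at most $\deg d$. By Lemma 6 it converges coefficientwise to $z^{n_i}Q_i(z)$. ∎

## 7. Reflection symmetry

Let $\gamma$ be the trivial character of the weight lattice in Case 1. In Case 2 put $\gamma(\nu)=e^{\pi\sqrt{-1}\,\nu(\omega_j^\vee)}$. As a point of the simply connected torus, $\gamma$ has stabilizer $\mathsf W_X$ in the Weyl group.

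Let $\mathsf X_i(u)$ be $\chi_q(V_{i,1})$ evaluated at
$$Y_{l,q^s}=\gamma(\omega_l)\exp\big(2\hbar\,e^{s\hbar\partial}(\omega_l,u)\big).\tag{10}$$
The coefficient of $\hbar^n$ in $\mathsf X_i$ is a differential polynomial of degree $n$. The next lemma is the form we need of the principle that $q$-characters deform the Miura transformation [FR].

**Lemma 10.** *For each $p$ there is a complex polynomial $\Omega_p$ in the $(\hbar\partial)^n\mathsf X_i$ such that*
$$\Omega_p=\hbar^{\deg J_p}\big(J_p+O(\hbar)\big).$$

*Proof.* Fix $i\in X$. Under (10), the element $\gamma(\omega_i)^{-1}Y_{i,q_i^{-1}}(1+A_{i,1}^{-1})$ becomes
$$\hbar^2d_i^2(u_i^2-2\partial u_i)+O(\hbar^3)$$
plus a differential polynomial in the $\hbar(\omega_l,u)$ with $l\neq i$.

By (F1), any polynomial in the $(\hbar\partial)^n\mathsf X_l$ is therefore a power series in the $\hbar\partial$-derivatives of the displayed series and of the $\hbar(\omega_l,u)$, $l\neq i$. The leading coefficients of these generators are algebraically independent. So the leading coefficient of our polynomial lies in the $i$-th algebra in (F7). This holds for every $i\in X$, so the leading coefficient lies in $\mathcal W$.

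For constant $u$, the $\mathsf X_i$ are ordinary characters evaluated at $\gamma e^{2\hbar u}$. These generate all Weyl-invariant regular functions on the torus. Hence some polynomial $\Omega$ in the $\mathsf X_i$ has derivative-free part $\hbar^{\deg J_p}(J_p^0+O(\hbar))$.

We now use induction on $\deg J_p$. Suppose the leading term of $\Omega-\hbar^{\deg J_p}J_p$ has degree at most $\deg J_p$. It lies in $\mathcal W$ and has zero derivative-free part. So it is a polynomial in the $\partial^nJ_{p'}$ with $\deg J_{p'}<\deg J_p$, in which every monomial contains a derivative.

Subtract from $\Omega$ the same polynomial in the $(\hbar\partial)^n\Omega_{p'}$. This raises the leading degree and leaves the derivative-free part unchanged. Finitely many such steps produce $\Omega_p$. ∎

**Proposition 11.** *Take a special boundary, and let $y=(q-1)^r$ with $r$ sufficiently large. Then $Q_i(1/z)=Q_i(z)$.*

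*Proof.* **Setup.** Complete $\mathbb F(z)$ in the $\hbar$-adic Gauss norm. The residue field is $\mathbb C(z)$. The operator $\partial=z\,d/dz$ has norm at most $1$, and $e^{s\hbar\partial}$ is the shift $z\mapsto q^sz$. Thus (10) converges for $\|u\|\le1$.

Pass to a local factor of $\mathcal A$, with residue character $\chi$. Realize this factor by upper triangular matrices with scalar diagonal. After conjugating by a diagonal matrix, we may assume $\|Q_l/\chi(Q_l)-1\|<1$ for all $l$.

We have $D_i=\gamma(\alpha_i)(1+O(\hbar))$ and $D_i(z)D_i(1/z)=1$. The quantum Cartan matrix is an even, invertible series in $\hbar\partial$. So there is a unique $u^D$ of norm at most $1$ for which (10) sends each $A^{-1}_{i,1}$ to $D_i(z)$. It satisfies $u^D(1/z)=-u^D(z)$. Put
$$u=u^D-\sum_l\alpha_l\,\frac{\sinh(d_l\hbar\partial)}{d_l\hbar\partial}\,\frac{\partial Q_l}{Q_l},\qquad u^*(z)=-u(1/z).$$
Then $\|u\|\le1$, and the reduction $\bar u$ is scalar. Relation (1) says that
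$$\mathsf X_i(u)=Y_{i,1}(u^D)\,T_{V_{i,1}}(z).$$

The element $u^*$ arises in the same way from $Q^*(z)=Q(1/z)$. Directly from the definition,
$$\mathcal T_V[Q^*](z)=D(M_-/M)\,\mathcal T_{V^\sigma}[Q](1/z).$$
By Proposition 5(5), the tuple $Q^*$ therefore also solves (1). Hence
$$\Omega_p(u)=\Omega_p(u^*)\quad\text{for all }p.\tag{11}$$

**The residue at the reflection point.** Put $z=e^x$. Let $\bar Q_l$ be the reduction of $\chi(Q_l)$, rescaled to norm $1$, and let $o_l$ be its order of vanishing at $x=0$. The functions $\bar u^D$ and $\bar u$ have at most simple poles at $x=0$. Their residues are $\nu^D$ and $\nu=\nu^D-\sum o_l\alpha_l$.

For $i\in X$ we have $b_i=\sinh(x-d_i\hbar)/\sinh(x+d_i\hbar)$. Also $\Psi_i(z)/\Psi_i(1/z)\to1$ as $r\to\infty$. So for large $r$ we get $\bar u_i^D=\coth x$, and hence
$$\langle\nu^D+\rho,\alpha_i^\vee\rangle=2\qquad(i\in X).$$

By Proposition 5(1), all eigenvalues of $T_{V_{i,1}}$ on $W$ have the same limit as $r\to\infty$. One of them is the eigenvalue on $w_+$, which corresponds to $u^D$. So $\Omega_p(\chi u)-\Omega_p(u^D)\to0$. For large $r$, Lemma 10 then gives $J_p(\bar u)=J_p(\bar u^D)$.

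The coefficient of $x^{-\deg J_p}$ in $J_p(\bar u)$ is a polynomial in $\nu$ with top part $J_p^0$. For $u=\nu/x$ we have $u_i^2-2\partial u_i=((\nu_i+1)^2-1)/x^2$. By (F7), these polynomials therefore generate the invariants of the $\rho$-shifted action of $\mathsf W_X$. Thus $\nu+\rho\in\mathsf W_X(\nu^D+\rho)$. It follows that
$$\text{all }o_l\text{ are even, and }\langle\nu+\rho,\alpha^\vee\rangle\text{ is even for every root }\alpha\text{ of }\mathfrak l.\tag{12}$$

**The parity argument.** Suppose $u\ne u^*$. Rescale $u-u^*$ to norm $1$, and let $g$ be a nonzero matrix entry of its reduction. Then $g$ is even in $x$. So $g=g_0x^{n-1}+\cdots$ with $g_0\ne0$ and $n$ odd.

By (11) and Lemma 10, $\|J_p(u)-J_p(u^*)\|\le|\hbar|\,\|u-u^*\|$. Reducing, we get
$$\int_0^1dJ_p\big(s\bar u+(1-s)\bar u^*\big)(g)\,ds=0 .$$
Both $\bar u$ and $\bar u^*$ equal $\nu/x+O(1)$. The term of lowest order in $x$ therefore gives $dJ_p(\nu/x)(g_0x^{n-1})=0$ for all $p$.

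By (F7), $g_0x^{n-1}$ is then an infinitesimal gauge transformation:
$$g_0x^{n-1}=\Big[\partial+p_{-1}-\frac\nu x,\ \sum_{\alpha>0}G_\alpha\,x^{\,n-\langle\rho,\alpha^\vee\rangle}\Big].$$
Here $\alpha$ runs over the positive roots of $\mathfrak l$, and $G_\alpha$ lies in the root space of $\alpha^\vee$. Not all $G_\alpha$ vanish. For a nonzero $G_\alpha$ of maximal height, the corresponding component of this equation gives $n=\langle\nu+\rho,\alpha^\vee\rangle$. This contradicts (12), since $n$ is odd.

Hence $u=u^*$, so $Q_l^*=cQ_l$ for a constant $c$ in the local algebra. Since $c^2=1$, we have $c=\pm1$. Since $o_l$ is even, $c=1$. ∎

## 8. Proof of Theorem 1

**(a)** Let $Q$ be the formal solution from Proposition 7. A symmetric Laurent polynomial with lowest term $z^{-n_i}$ is monic of degree $n_i$ in $z+z^{-1}$. This property amounts to a family of linear equations on the coefficients of $Q_i$. Those coefficients are Laurent polynomials in $y$ and rational in $\xi,\eta$.

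By Propositions 9 and 11, for each special boundary the equations hold for infinitely many $y$, and hence for all $y$. Special boundaries are Zariski dense, so the equations hold identically. Uniqueness is part of Proposition 7, and the limit formula is Lemma 6.

**(b)** In Case 1, apply a character of $\mathcal A$ to (1).

In Case 2, replace $\xi$ by $\xi+\epsilon$ with $\epsilon$ an indeterminate, so that (a) applies. Extend the $\epsilon$-adic valuation to $\overline{\mathbb F(\epsilon)}$. The Taylor coefficients of the $T_V$ are commuting integral matrices. They can be triangularized simultaneously over the valuation ring. So every joint eigenvalue at $\epsilon=0$ is the reduction of a joint eigenvalue over $\overline{\mathbb F(\epsilon)}$.

By (a), the latter eigenvalue is $\mathcal T_V[Q]$ for scalar polynomials $Q_i$ of degree $n_i$ in $z+z^{-1}$. Rescale each $Q_i$ to be integral with nonzero reduction. This does not change $\mathcal T_V[Q]$. Clearing the $Q$-denominators in (1) and reducing gives (b).

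**(c)** Use (F1) to write $\chi_q(V_{i,1})-Y_{i,1}(1+A_{i,q_i}^{-1})$ as a polynomial in the $Y_{l,a}^{\pm1}$, $l\neq i$, and the $Y_{i,q^n}(1+A^{-1}_{i,q^nq_i})$. This difference involves no variable $Y_{i,q^n}$ with $n\le0$. Considering the least $n$ that occurs shows that only generators with $n>0$ appear.

Under the stated hypotheses, all these terms are regular at $z=s/q_i$. The eigenvalue is also regular there. So the remaining term
$$\frac{Q_i(z/q_i)}{Q_i(zq_i)}\big(1+\mathfrak a_i(zq_i)\big)$$
is regular at $z=s/q_i$. This forces $\mathfrak a_i(s)=-1$. ∎

**Remark.** For $\mathfrak{sl}_2$, relation (1) for $V=V_{1,1}$ is the linear equation
$$T(z)Q(qz)=Q(z/q)+D(qz)Q(q^3z).$$
For generic $\xi\eta$, a solution in $z^{-n_1}\operatorname{End}(W[\mu])[[z]]$ is determined by its leading coefficient. Every such solution is therefore our $Q(z)$ times a constant matrix. In particular it is a symmetric Laurent polynomial, and it forms a commuting family whenever it commutes with $T$. These are the properties conjectured in [VW] for the oscillator trace. I have not tracked the normalization of that trace.
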